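# Symmetric expectation thresholds and the recovery of arbitrary planted subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let an increasing family be invariant under a permutation group. We prove that its fractional expectation threshold is attained, up to an absolute constant, by an integral cover invariant under the same group. This answers two questions of Kahn and Kalai from 2007. It also proves the conjecture of Dubroff, Kahn and Park that the fractional and subgraph expectation thresholds of every graph agree up to a constant. Talagrand's expectation threshold conjecture and the second Kahn–Kalai conjecture, both settled recently, follow from this one statement.

We also show that subgraph counts determine the minimum mean squared error curve of every planted subgraph, up to a constant factor in the noise level. The formula is asymptotically exact whenever the average degree is much larger than the logarithm of the maximum degree.

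## 1. Introduction

We identify a graph with its edge set, and all logarithms are natural. Let $N(J,H)$ be the number of copies of $J$ in $H$. Put $N(J)=N(J,K_n)$ and $N(\varnothing)=1$. The *subgraph expectation threshold* of a nonempty $H\subseteq K_n$ is
$$p_E(H)=\max_{\varnothing\ne J\subseteq H}N(J)^{-1/|J|}.$$

Lee, Pernice, Rajaraman and Zadik [LPRZ] give two descriptions of how well a planted copy of $H$ can be recovered from $G(n,p)$. The first uses subgraph counts and requires $H$ to be dense. The second applies to all $H$, but optimizes over fractional covers. Behind this split is an older question: do subgraph counts already see everything that fractional covers see? We show that they do, and that the same is true for every symmetry group.

### 1.1 The questions and the best previous results

Let $X$ be a finite set and let $\mathcal F\subseteq 2^X$ be a nonempty increasing family with $\varnothing\notin\mathcal F$. Let $p_c(\mathcal F)$ be the $p$ at which a $p$-random subset of $X$ lies in $\mathcal F$ with probability $1/2$.

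A *cover* of $\mathcal F$ is a family $\mathcal G$ such that every member of $\mathcal F$ contains a member of $\mathcal G$. Its *cost* at $p$ is $\sum_{S\in\mathcal G}p^{|S|}$. A *fractional cover* is a system of weights $c_S\ge0$ with $\sum_{S\subseteq H}c_S\ge1$ for every $H\in\mathcal F$. Its cost is $\sum_S c_Sp^{|S|}$. Let $q(\mathcal F)$, respectively $q_f(\mathcal F)$, be the largest $p\in[0,1]$ at which some cover, respectively fractional cover, has cost at most $1/2$.

If $\Gamma$ is a group of permutations of $X$ preserving $\mathcal F$, define $q_\Gamma(\mathcal F)$ in the same way using only $\Gamma$-invariant covers. Then
$$q_\Gamma(\mathcal F)\le q(\mathcal F)\le q_f(\mathcal F)\le p_c(\mathcal F).$$
We write $q(H)$, $q_f(H)$ and $p_c(H)$ when $\mathcal F$ is the property of containing a copy of $H$.

Kahn and Kalai [KK, Questions 3 and 4 of the arXiv version] asked whether there is an absolute constant $K$ such that

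* **(Q1)** $q(H)\le Kp_E(H)$ for every graph $H$;
* **(Q2)** $q(\mathcal F)\le Kq_{\operatorname{Aut}(\mathcal F)}(\mathcal F)$ for every $\mathcal F$.

Dubroff, Kahn and Park [DKP1, Conjectures 1.6 and 1.7] conjectured the stronger form $q_f(H)\le Kp_E(H)$ of (Q1).

The best previous results are as follows.

* Frankston, Kahn, Narayanan and Park [FKNP] proved
$$p_c(\mathcal F)\le C\,q_f(\mathcal F)\log(2\ell),\tag{1}$$
where $C$ is absolute and $\ell$ is the largest size of a minimal member of $\mathcal F$. Park and Pham [PP] proved (1) with $q$ in place of $q_f$.
* OpenAI proved Talagrand's conjecture [T2] that $q_f\le Cq$ [O1]. They also proved the second Kahn–Kalai conjecture, $p_c(H)\le Cp_E(H)\log(2|H|)$ [O2]. Neither statement answers (Q1): the first does not provide an invariant cover, and the second loses a logarithm.
* Dubroff, Kahn and Park [DKP1] proved $q_f(H)\le Cp_E(H)\log^2n$. In [DKP2] they proved the counting form (2) below when $F$ is a clique, a cycle or a bounded-degree forest.
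* Tran [Tr] proved $q_f(H)\le Cp_E(H)\log(2|H|)$. He removed the logarithm when $H$ is a tree, or has average degree at least the logarithm of its maximum degree.

To our knowledge, (Q1), (Q2) and the Dubroff–Kahn–Park conjecture have remained open.

### 1.2 New results

**Theorem 1.** *There is an absolute constant $K$ such that, for every $\mathcal F$ as above and every group $\Gamma$ preserving it,*
$$q_f(\mathcal F)\le K\,q_\Gamma(\mathcal F).$$

This answers (Q2). The trivial group gives the theorem of [O1], which we do not assume. Our proof gives $K=32e^{800}$, which we have not tried to optimize.

**Corollary 2 (the Dubroff–Kahn–Park conjecture).** *Every nonempty $H\subseteq K_n$ satisfies $q_f(H)\le Kp_E(H)$. Moreover, for every nonempty $F\subseteq K_n$,*
$$N(F,H)\le N(F)\,\bigl(2Kp_E(H)\bigr)^{|F|}.\tag{2}$$
*The same holds for subsets of any finite set with a group action, where "copy" means image under the group. In particular it holds for hypergraphs, with a constant independent of the uniformity.*

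This answers (Q1). With (1), it also implies the second Kahn–Kalai conjecture. More generally, we obtain the following.

**Corollary 3 (symmetric Kahn–Kalai theorem).** *There is an absolute constant $K'$ such that $p_c(\mathcal F)\le K'q_\Gamma(\mathcal F)\log(2\ell)$ for all $\mathcal F$ and $\Gamma$ as above.*

Thus every nontrivial increasing graph property has a list of *unlabelled* witnesses with two features. Every graph with the property contains a witness. And the expected total number of copies of witnesses in $G(n,p)$ is at most $1/2$ for some $p=\Omega(p_c/\log n)$.

We now turn to recovery. Let $H^*$ be a uniformly random copy of $H$ in $K_n$, and let $G$ be its union with an independent $G(n,p)$. Write $P_p$ for the law of $G$ and $Q_p$ for the law of $G(n,p)$. Suppose $H$ has $k\ge1$ edges, $v$ non-isolated vertices and maximum degree $\Delta$. As in [LPRZ], set
$$\operatorname{MMSE}(p)=\frac1k\,\mathbb E\bigl\|\mathbf 1_{H^*}-\mathbb E[\mathbf 1_{H^*}\mid G]\bigr\|_2^2 .$$
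For $p>0$, let $J_p\subseteq H$ be a *rarest subgraph*, meaning a possibly empty minimizer of $N(J)p^{|J|}$. Put
$$\theta(p)=\frac{|J_p|}{k},\qquad \Lambda(p)=-\log\bigl(N(J_p)p^{|J_p|}\bigr),\qquad \kappa=\min\{k\log4,\ 6v\log(3\Delta)\}.$$

**Theorem 4.** *For every $n$, every nonempty $H\subseteq K_n$, every $p\in(0,1)$ and every $s>0$:*

*(a)* $\displaystyle\ \theta(pe^{s})-\frac{\kappa}{sk}\le 1-\operatorname{MMSE}(p)\le\theta(pe^{-s})+\frac{\kappa}{sk}$;

*(b)* $\ \Lambda(p)\le D_{\mathrm{KL}}(P_p\,\|\,Q_p)\le\Lambda(p)+\kappa$;

*(c)* $\ 1-\operatorname{MMSE}(p)\le 2eK\,p_E(H)/p$.

So the recoverable fraction of $H$ is the fraction lying in its rarest subgraph. For every graph, this holds to accuracy $\varepsilon$ after changing $p$ by a factor depending only on $\varepsilon$.

If $k\gg v\log(3\Delta)$, take $s=\sqrt{\kappa/k}$. Then the formula holds to accuracy $o(1)$ after changing $p$ by a factor $1+o(1)$. The sharp formula of [LPRZ], which extends [MNSSZ], requires $k\gg v\log v$. Ours covers, for example, all $d$-regular graphs with $d\to\infty$ arbitrarily slowly, including spanning ones.

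Some hypothesis is needed for sharpness. For a single edge, $\theta$ is a step function, whereas $1-\operatorname{MMSE}(p)=(1-(1-p)^m)/(mp)$ with $m=\binom n2$. This example also shows that the rate in (c) is optimal.

### 1.3 Outline

Sections 2–4 prove Theorem 1. If there is no cheap invariant cover, duality gives a random ordered member of $\mathcal F$ whose initial segments are spread in a weak sense (Section 2). The main step is to show that all these segments can be handled *simultaneously* by one product measure (Section 3). This rules out a cheap fractional cover (Section 4). Section 5 proves Theorem 4, of which only part (c) uses Theorem 1.

## 2. Invariant covers and prefix-spread measures

**Definition.** Let $\rho\in(0,1]$. Let $A_0,\dots,A_L$ be pairwise disjoint random subsets of $X$ with $|A_i|\le2^i$, and put $A_{\le i}=A_0\cup\dots\cup A_i$. The sequence is *$\rho$-prefix-spread* if
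$$\mathbb P(T\subseteq A_{\le i})\le 8^{2^i}\rho^{|T|}\qquad\text{for all }0\le i\le L\text{ and }T\subseteq X.\tag{3}$$

The factor $8^{2^i}$ makes (3) much weaker than the usual spread condition, and easy to obtain.

Fix $L$ with $2^{L+1}>|X|$. For a sequence $\omega=(x_1,\dots,x_h)$ of distinct elements of $X$, put
$$A_i(\omega)=\{x_j:2^i\le j<2^{i+1}\}.$$

**Lemma 5.** *Let $\Omega$ be a nonempty $\Gamma$-invariant set of such sequences, and let $\rho\in(0,1]$. At least one of the following holds.*

1. *There is a $\Gamma$-invariant family $\mathcal G$ with $\sum_{T\in\mathcal G}\rho^{|T|}\le1/2$ such that the underlying set of every $\omega\in\Omega$ contains a member of $\mathcal G$.*
2. *Some probability measure on $\Omega$ makes $A_0,\dots,A_L$ a $\rho$-prefix-spread sequence.*

*Proof.* Suppose the second alternative fails. By the minimax theorem there is a probability vector $(z_{i,T})$ such that
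$$\sum_{i=0}^L\ \sum_{T\subseteq A_{\le i}(\omega)}\frac{z_{i,T}}{8^{2^i}\rho^{|T|}}>1\qquad\text{for every }\omega\in\Omega.\tag{4}$$
Since $\Omega$ is invariant, averaging $z$ over $\Gamma$ preserves (4). So we may assume that $z$ is invariant.

Let $\mathcal G$ consist of the sets $T$ with $z_{i,T}\ge2\rho^{|T|}$ for some $i$. This family is invariant and has cost at most $1/2$ at $\rho$. Suppose some $\omega$ contains no member of $\mathcal G$. Since $|A_{\le i}|\le2^{i+1}-1$, the left side of (4) is then at most
$$\sum_{i\ge0}2\cdot2^{2^{i+1}-1}\,8^{-2^i}=\sum_{i\ge0}2^{-2^i}<1,$$
a contradiction. ∎

## 3. The coupling theorem

**Theorem 6.** *Every $\rho$-prefix-spread sequence $A_0,\dots,A_L$ can be coupled with i.i.d. random variables $g(x)\in(0,1]$, $x\in X$, satisfying $\mathbb Eg(x)\le8\rho$, so that with probability at least $3/4$,*
$$\sum_{x\in A_i}\log\frac1{g(x)}\le200\cdot2^i\qquad\text{for all }0\le i\le L.\tag{5}$$

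The variables $g(x)$ are independent of each other, but not of the sets $A_i$.

Here is the idea. Take a table of independent uniform numbers indexed by $X$, and *plant* a set in it by multiplying the entries of that set by $\rho$. By (3), planting $A_{\le t}$ gives a likelihood ratio with second moment $e^{O(2^t)}$. A transport inequality then restores the uniform law at cost $O(2^t)$. Using a fresh table for each scale would give $\mathbb Eg=O(L\rho)$, a logarithmic loss.

We therefore reuse tables. A table can be reused once the set planted in it has been revealed. However, revealing an element too early can destroy the spread of later sets. So each element is revealed after a delay $r$ of its own, and occupies a table for $r+1$ steps. In exchange, it is unpredictable enough to be planted at the lower level
$$\rho_r=2^{-r}\rho .$$
The sum of the levels of all the tables is then at most $\sum_{r\ge0}(r+1)\rho_r=4\rho$.

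### 3.1 A transport inequality

The next lemma is an exponential-moment variant of Talagrand's transportation inequality for the exponential measure [T1]. It uses the Knothe–Rosenblatt map.

**Lemma 7.** *Let $(Z,Y)$ be a random vector in $(0,1)^a\times(0,1)^b$ with bounded density $f$, where $a\ge0$. Let $F_j$ be the conditional distribution function of $Y_j$ given $(Z,Y_1,\dots,Y_{j-1})$, and put $\eta_j=F_j(Y_j)$. Then $\eta$ is uniform on $(0,1)^b$ and independent of $Z$. Moreover,*
$$\Xi=\sum_{j=1}^b\log\cosh\Bigl(\frac14\log\frac{\eta_j}{Y_j}\Bigr)\qquad\text{satisfies}\qquad \mathbb Ee^{\Xi/2}\le\Bigl(\int f^2\Bigr)^{1/4}.$$

*Proof.* Each $\eta_j$ is uniform conditionally on $(Z,Y_1,\dots,Y_{j-1})$, and these variables determine $\eta_1,\dots,\eta_{j-1}$. This proves the first assertion.

Let $\phi$ be a probability density on $(0,1)$ with distribution function $F$. The function $\Psi(y)=\frac14(\sqrt y+\sqrt{F(y)})^2$ increases from $0$ to $1$. For almost every $y$ with $\phi(y)>0$ we have $F(y)>0$, and the AM–GM inequality gives
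$$\Psi'=\frac{\sqrt y+\sqrt F}{4}\Bigl(\frac1{\sqrt y}+\frac{\phi}{\sqrt F}\Bigr)\ge\sqrt\phi\;\frac{\sqrt y+\sqrt F}{2(yF)^{1/4}}=\sqrt\phi\,\cosh\Bigl(\frac14\log\frac Fy\Bigr).$$
Integrating, a random variable $\xi$ with density $\phi$ satisfies
$$\mathbb E\Bigl[\phi(\xi)^{-1/2}\cosh\Bigl(\frac14\log\frac{F(\xi)}{\xi}\Bigr)\Bigr]\le1.\tag{6}$$

Let $f_Z$ be the density of $Z$, with $f_Z=1$ if $a=0$. Put $h=f(Z,Y)/f_Z(Z)$. This is the product of the successive conditional densities of the $Y_j$. Applying (6) conditionally for $j=b,\dots,1$ gives $\mathbb E[h^{-1/2}e^{\Xi}]\le1$. Two applications of Cauchy–Schwarz now give
$$\mathbb Ee^{\Xi/2}\le\bigl(\mathbb Eh^{1/2}\bigr)^{1/2}\le\Bigl(\mathbb Ef(Z,Y)\cdot\mathbb E\frac1{f_Z(Z)}\Bigr)^{1/4}.$$
Finally, $\mathbb Ef(Z,Y)=\int f^2$ and $\mathbb E[1/f_Z(Z)]\le1$. ∎

### 3.2 Choosing the delays

We may assume that the sets $A_i$ are defined on a finite probability space $\Omega$ in which every point has positive probability. Put $A_i=\varnothing$ for $i>L$.

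We construct successively finer partitions $\mathcal P_{-1}=\{\Omega\},\mathcal P_0,\mathcal P_1,\dots$ of $\Omega$. We also construct disjoint random sets $V_0,V_1,\dots$ of pairs $(x,i)$ with $x\in A_i$. The set $V_t$ consists of the pairs *revealed at time $t$*, and it is constant on each cell of $\mathcal P_t$. Each step is a density-restoring partition in the style of [GPW]. Related uses of maximal violators of spreadness appear in [ALWZ, Tr].

At time $t\ge0$, the *pending* pairs are
$$B_t=\{(x,i):0\le i\le t,\ x\in A_i\}\setminus(V_0\cup\dots\cup V_{t-1}).$$
For $V\subseteq X\times\{0,\dots,t\}$, define
$$\pi_t(V)=\prod_{(x,i)\in V}\rho_{t+1-i}.$$

Split each cell $u$ of $\mathcal P_{t-1}$ as follows. Start with $u'=u$, and repeat these steps while $u'$ is nonempty.

1. Choose an inclusion-maximal $V$ with $\mathbb P(V\subseteq B_t\mid u')\ge\pi_t(V)$. One exists because the empty set satisfies this inequality.
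2. Make the nonempty event $u''=u'\cap\{V\subseteq B_t\}$ a cell of $\mathcal P_t$. On this cell, set $V_t=V$ and $\gamma_t=\mathbb P(u'\mid u)$.
3. Remove $u''$ from $u'$.

We record three properties. First,
$$\mathbb P(T\subseteq B_t\setminus V_t\mid\mathcal P_t)\le\pi_t(T)\qquad\text{for all }T\subseteq X\times\{0,\dots,t\}.\tag{7}$$
On a cell $u''$, this is trivial if $T$ is empty or meets $V$. Otherwise maximality gives
$$\mathbb P(V\cup T\subseteq B_t\mid u')<\pi_t(V)\pi_t(T)\le\mathbb P(u''\mid u')\,\pi_t(T),$$
which yields (7).

Second, by construction,
$$\mathbb P(u''\mid u)\ge\gamma_t\,\pi_t(V_t)\qquad\text{on }u''.\tag{8}$$

Third, $\mathbb P(\gamma_t\le\varepsilon\mid u)\le\varepsilon$ for every $\varepsilon>0$. Indeed, all cells with $\gamma_t\le\varepsilon$ lie inside the first remainder $u'$ of conditional probability at most $\varepsilon$. It follows that $\mathbb E[\gamma_t^{-1/2}\mid\mathcal P_{t-1}]\le2$. Hence the $\mathcal P_{t-1}$-measurable variable $D_t=\prod_{0\le s<t}\gamma_s^{-1}$ satisfies
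$$\mathbb ED_t^{1/2}\le2^t.\tag{9}$$

Choose $R\ge0$ with $\rho_{R+1}<\min_\omega\mathbb P(\omega)$. Applying (7) to singletons shows that every pair $(x,i)$ with $x\in A_i$ is revealed by time $i+R$. So the sets
$$A_{i,r}=\{x:(x,i)\in V_{i+r}\},\qquad0\le r\le R,$$
partition $A_i$, and $A_{i,r}$ is $\mathcal P_{i+r}$-measurable. Put $A_{i,r}=\varnothing$ for $i<0$. The triples *active at time $t$* form the set
$$W_t=\{(x,i,r):x\in A_{i,r},\ i\le t\le i+r\}.$$
Note that $|W_t|<2^{t+1}$.

**Lemma 8.** *Let $0\le t\le L$ and let $u$ be a cell of $\mathcal P_{t-1}$. For every fixed set $T$ of triples $(x,i,r)$ with $0\le i\le t\le i+r$ and $r\le R$,*
$$\mathbb P(T\subseteq W_t\mid u)\le D_t(u)\,32^{2^t}\prod_{(x,i,r)\in T}\rho_r .$$

*Proof.* For $s\ge t$, let $T_s=\{(x,i):(x,i,s-i)\in T\}$. Then $T\subseteq W_t$ exactly when $T_s\subseteq V_s$ for all $s\ge t$.

Suppose $s>t$. All pairs in $T_s$ have $i\le s-1$, so $T_s\subseteq V_s$ implies $T_s\subseteq B_{s-1}\setminus V_{s-1}$. By (7),
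$$\mathbb P(T_s\subseteq V_s\mid\mathcal P_{s-1})\le\prod_{(x,i)\in T_s}\rho_{s-i}.$$
The events $\{T_{s'}\subseteq V_{s'}\}$ with $s'<s$ are $\mathcal P_{s-1}$-measurable. We can therefore apply this bound successively, from the largest $s$ down to $s=t+1$. It remains to show that
$$\mathbb P(T_t\subseteq V_t\mid u)\le D_t(u)\,32^{2^t}\prod_{(x,i)\in T_t}\rho_{t-i}.\tag{10}$$

Assume the left side is positive. Let $S$ be the value of $V_0\cup\dots\cup V_{t-1}$ on $u$. Then $S$ and $T_t$ are disjoint. Since the $A_i$ are disjoint, the pairs in $S\cup T_t$ have distinct first coordinates. On the event $u\cap\{T_t\subseteq V_t\}$, all these coordinates lie in $A_{\le t}$. So (3) gives
$$\mathbb P\bigl(u\cap\{T_t\subseteq V_t\}\bigr)\le8^{2^t}\rho^{|S|+|T_t|}.$$
On the other hand, $\rho_{s+1-i}\ge\rho_{t-i}$ for $s<t$, so (8) gives
$$\mathbb P(u)\ge D_t(u)^{-1}\prod_{(x,i)\in S}\rho_{t-i}.$$
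Dividing, we obtain
$$\mathbb P(T_t\subseteq V_t\mid u)\le D_t(u)\,8^{2^t}\prod_{(x,i)\in S\cup T_t}2^{t-i}\prod_{(x,i)\in T_t}\rho_{t-i}.$$
At most $2^i$ pairs in $S\cup T_t$ have second coordinate $i$, and $\sum_{i\le t}(t-i)2^i\le2^{t+1}$. So the first product is at most $4^{2^t}$, which proves (10). ∎

### 3.3 Reusing the tables

Let $U_{i,r}(x)$, for $0\le r\le R$, $-r-1\le i\le L$ and $x\in X$, be independent uniform variables on $(0,1)$, independent of $\omega\in\Omega$. Define *reference tables*
$$Y^\circ_{i,r}(x)=\begin{cases}\rho_rU_{i,r}(x),&x\in A_{i,r},\\ U_{i,r}(x),&x\notin A_{i,r}.\end{cases}$$
For $-1\le t\le L$, let $u_t$ be the cell of $\mathcal P_t$ containing $\omega$, and put
$$I_t=\{(i,r):0\le r\le R,\ t-r\le i\le t\}.$$
We write $Y^\circ_I$ for the collection of tables with indices in $I$.

Fix $0\le t\le L$. Conditionally on $u_{t-1}=u$, the vector $Y^\circ_{I_t}$ has density
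$$f_u(y)=\mathbb E\Bigl[\prod_{(x,i,r)\in W_t}\rho_r^{-1}\mathbf 1\{y_{i,r}(x)\le\rho_r\}\Bigm|u\Bigr].$$
Let $W,W'$ be independent samples of $W_t$ conditioned on $u$. Given $W$, there are at most $4^{2^t}$ possible values of $W\cap W'$. Applying Lemma 8 to each of them gives
$$\int f_u^2=\mathbb E\prod_{(x,i,r)\in W\cap W'}\rho_r^{-1}\le D_t(u)\,128^{2^t}.\tag{11}$$

We now define new tables $Y_{i,r}$ on the same probability space, working backwards from $t=L$ to $t=-1$. We maintain two properties.

* **(I)** $(u_t,Y_{I_t})$ has the same law as $(u_t,Y^\circ_{I_t})$.
* **(II)** Every table defined so far satisfies $Y_{i,r}(x)\le\rho_r$ for all $x\in A_{i,r}$.

Start with $Y_{I_L}=Y^\circ_{I_L}$, so that both properties hold for $t=L$.

Suppose they hold at some $t\ge0$. Since $u_{t-1}$ is a function of $u_t$, the conditional density of $Y_{I_t}$ given $u_{t-1}=u$ is $f_u$. Apply Lemma 7 conditionally on $u_{t-1}$, with
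$$Z=Y_{I_t\cap I_{t-1}},\qquad Y=(Y_{t,r}(x))_{r,x}.$$
We obtain independent uniform variables $\eta_{t,r}(x)$ that are jointly independent of $(u_{t-1},Y_{I_t\cap I_{t-1}})$.

The indices in $I_{t-1}\setminus I_t$ are $(t-1-r,r)$ for $0\le r\le R$. Define
$$Y_{t-1-r,\,r}(x)=\begin{cases}\rho_r\,\eta_{t,r}(x),&x\in A_{t-1-r,\,r},\\ \eta_{t,r}(x),&\text{otherwise.}\end{cases}\tag{12}$$
Property (II) is preserved. To check (I), note that $A_{t-1-r,r}$ is determined by $u_{t-1}$. The reference tables $Y^\circ_{t-1-r,r}$ are obtained by the same rule (12) from the uniform variables $U_{t-1-r,r}(x)$. Those variables are likewise jointly independent of $(u_{t-1},Y^\circ_{I_t\cap I_{t-1}})$. So (I) holds at $t-1$, and the construction is complete.

Put
$$\delta_{t,r}(x)=\log\frac{\eta_{t,r}(x)}{Y_{t,r}(x)},\qquad\Xi_t=\sum_{r,x}\log\cosh\frac{\delta_{t,r}(x)}4 .$$
Lemma 7, (11), (9) and the inequality $2t\le2^t$ give
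$$\mathbb Ee^{\Xi_t/2}\le128^{2^t/4}\,\mathbb ED_t^{1/4}\le128^{2^t/4}\,2^{t/2}\le4^{2^t}.$$
By Markov's inequality, $\mathbb P(\Xi_t>6\cdot2^t)\le(4e^{-3})^{2^t}\le5^{-2^t}$. These bounds sum to less than $1/4$. So with probability at least $3/4$,
$$\Xi_t\le6\cdot2^t\qquad\text{for all }0\le t\le L.\tag{13}$$

### 3.4 Proof of Theorem 6

By (I) at $t=-1$, all entries of $Y_{I_{-1}}$ are independent and uniform. Define
$$g(x)=\max_{(j,r)\in I_{-1}}\min\Bigl\{1,\Bigl(\frac{\rho_r}{Y_{j,r}(x)}\Bigr)^2\Bigr\}.$$
These variables are i.i.d. The term indexed by $(j,r)$ has mean at most $2\rho_r$, and there are $r+1$ such terms for each $r$. Therefore
$$\mathbb Eg(x)\le\sum_{r\ge0}2(r+1)\rho_r=8\rho .$$

By (12), $Y_{t-1-r,r}(x)\le Y_{t,r}(x)e^{|\delta_{t,r}(x)|}$ for all $0\le t\le L$. Let $x\in A_{i,r}$, so that $Y_{i,r}(x)\le\rho_r$ by (II). Apply the preceding inequality at $t=i,\ i-(r+1),\ i-2(r+1),\dots$ for as long as $t\ge0$. We reach an index $(j,r)\in I_{-1}$ with
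$$Y_{j,r}(x)\le\rho_r\exp\Bigl(\sum_{t=0}^i|\delta_{t,r}(x)|\Bigr).$$
For $x\in A_i$, write $r(x)$ for the $r$ with $x\in A_{i,r}$. We have shown that
$$\log\frac1{g(x)}\le2\sum_{t=0}^i|\delta_{t,r(x)}(x)|\qquad(x\in A_i).\tag{14}$$

We next use the inequality
$$|z|\le\varepsilon+\varepsilon^{-1}\log\cosh z\qquad(0<\varepsilon\le1).\tag{15}$$
For $\varepsilon<1$, concavity of the logarithm gives
$$\log\cosh z\ge\varepsilon|z|-\tfrac{1+\varepsilon}2\log(1+\varepsilon)-\tfrac{1-\varepsilon}2\log(1-\varepsilon)\ge\varepsilon|z|-\varepsilon^2 ,$$
which is (15). The case $\varepsilon=1$ follows by continuity.

Assume (13), and let $t\le i$. Apply (15) with $\varepsilon=2^{(t-i)/2}$ to obtain
$$\sum_{x\in A_i}|\delta_{t,r(x)}(x)|\le4\bigl(\varepsilon2^i+\varepsilon^{-1}\Xi_t\bigr)\le28\cdot2^{(t+i)/2}.$$
Summing over $t\le i$ and using (14),
$$\sum_{x\in A_i}\log\frac1{g(x)}\le\frac{56}{1-2^{-1/2}}\,2^i\le200\cdot2^i .$$
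This proves (5). ∎

## 4. Proof of Theorem 1 and its corollaries

This last step follows the selector-to-rounding method of [DKP0, Ph], in the form used in [O1]. In particular, the weights $w_H$ below are Pham's. Lemma 5 and Theorem 6 replace the selector estimates of those papers, which assume that there is no cheap cover at all.

*Proof of Theorem 1.* Let $(c_S)$ be a fractional cover of cost at most $1/2$ at some $p\in(0,1]$. After averaging over $\Gamma$, we may assume that it is invariant. Put $K=32e^{800}$ and $\rho=p/K$. Suppose, for a contradiction, that $\mathcal F$ has no invariant cover of cost at most $1/2$ at $\rho$.

Since $c_\varnothing\le1/2$, every $H\in\mathcal F$ satisfies
$$m_H:=\sum_{\varnothing\ne S\subseteq H}c_S\ge\frac12 .$$
Define
$$w_H(x)=\frac1{m_H}\sum_{S:\ x\in S\subseteq H}\frac{c_S}{|S|},$$
so that $\sum_{x\in H}w_H(x)=1$.

Let $\Omega$ consist of all orderings $(x_1,\dots,x_h)$ of all members $H\in\mathcal F$ for which $w_H(x_1)\ge\dots\ge w_H(x_h)$. This set is $\Gamma$-invariant because $(c_S)$ is. By Lemma 5, it carries a measure that is $\rho$-prefix-spread. Let $g$ be given by Theorem 6, and put
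$$\Sigma=\sum_{S\ne\varnothing}c_S\prod_{x\in S}\bigl(e^{800}g(x)\bigr).$$
The $g(x)$ are independent and $e^{800}\,\mathbb Eg(x)\le p/4$. Hence
$$\mathbb E\Sigma\le\sum_{S\ne\varnothing}c_S(p/4)^{|S|}\le\frac18 .\tag{16}$$

Now consider an outcome satisfying (5), with ordering $(x_1,\dots,x_h)$ of $H$. Put $d(x)=\log(1/g(x))\ge0$. If $j\le h$ and $2^i\le j<2^{i+1}$, then
$$d(x_1)+\dots+d(x_j)\le200(2^{i+1}-1)\le400j .$$
The weights $w_H(x_j)$ are nonincreasing and sum to $1$. Summation by parts therefore gives
$$\sum_{\varnothing\ne S\subseteq H}\frac{c_S}{m_H}\cdot\frac1{|S|}\sum_{x\in S}d(x)=\sum_{x\in H}w_H(x)d(x)\le400 .$$
By Markov's inequality, the nonempty $S\subseteq H$ with $\sum_{x\in S}d(x)\le800|S|$ have total weight $\sum c_S\ge m_H/2\ge1/4$. Each such $S$ contributes at least $c_S$ to $\Sigma$.

So $\Sigma\ge1/4$ with probability at least $3/4$, and $\mathbb E\Sigma\ge3/16$. This contradicts (16). ∎

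*Proof of Corollary 2.* Let $\Gamma=S_n$ act on the edges of $K_n$, and let $\mathcal F$ be the property of containing a copy of $H$. An invariant cover of cost at most $1/2$ at $p$ contains all copies of some nonempty $J\subseteq H$. Thus $N(J)p^{|J|}\le1/2$, and so $q_\Gamma(\mathcal F)\le p_E(H)$. Theorem 1 gives $q_f(H)\le Kp_E(H)$.

If $N(F,H)>0$, give each copy of $F$ the weight $1/N(F,H)$. This is a fractional cover, and its cost is $1/2$ at $p=\bigl(N(F,H)/(2N(F))\bigr)^{1/|F|}$. Hence this $p$ is at most $Kp_E(H)$, which implies (2). The argument uses nothing specific to this group action. ∎

*Proof of Corollary 3.* Combine Theorem 1 with (1). ∎

## 5. Planted subgraphs

Let $A$ be a uniformly random copy of $H$, and put $M(p)=\mathbb E\,p^{-|A\cap H|}$ for $p>0$. By double counting,
$$\mathbb P(T\subseteq A)=N(T,H)/N(T).\tag{17}$$

**Lemma 9.** *For all $p>0$, we have $\log M(p)\le\Lambda(p)+\kappa$.*

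*Proof.* Since $\Lambda\ge0$, we may assume $p<1$. By (17) and $N(T,H)\le2^k$,
$$M(p)\le\sum_{T\subseteq H}\frac{N(T,H)}{N(T)p^{|T|}}\le4^ke^{\Lambda(p)}.$$
It remains to show that $M(p)\le(3\Delta)^{6v}e^{\Lambda(p)}$.

Write $v(J)$ for the number of non-isolated vertices of $J$, and $\operatorname{aut}(J)$ for its number of automorphisms on those vertices. Put $\mu(J)=n^{-v(J)}p^{-|J|}$. This is multiplicative over vertex-disjoint unions. Since $N(J)\le n^{v(J)}/\operatorname{aut}(J)$,
$$\operatorname{aut}(J)\,\mu(J)\le e^{\Lambda(p)}\qquad(J\subseteq H).\tag{18}$$

Write $A=\sigma(H)$ for a uniformly random injection $\sigma:V(H)\to[n]$. Let $T=\{e\in H:\sigma(e)\in H\}$, and let $\psi$ be the restriction of $\sigma$ to $V(T)$. The map $\psi$ determines $T$, and $|T|=|A\cap H|$. Using $n(n-1)\cdots(n-j+1)\ge(n/e)^j$, we get
$$M(p)\le e^v\sum_\psi\mu(T),\tag{19}$$
where the sum is over all maps $\psi$ that can occur.

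Fix $\psi$. For a component $C$ of $T$, let $C_1$ and $C_2$ be the subgraphs of $H$ induced on $V(C)$ and on $\psi(V(C))$. Call $C$ *full* if
$$|C_1|+|C_2|-2|C|<v(C).$$
Define $b>0$ by $p^b=n^{-2}$. A component that is not full is of one of two kinds.

* If $v(C)\le b$, then $|C|\le b(v(C)-1)/2$. So $n\mu(C)\le1$.
* If $v(C)>b$, then $|C_1|+|C_2|-2|C|>b$. So $n\mu(C)\le\sqrt{\mu(C_1)\mu(C_2)}$.

Let $T_0$ be the union of the full components, and let $c$ be the number of other components. Let $J_1$ be the union of $T_0$ with the graphs $C_1$ for components of the second kind. Let $J_2$ be the union of $\psi(T_0)$ with the corresponding graphs $C_2$. Both are vertex-disjoint unions inside $H$, so each has at least $\operatorname{aut}(T_0)$ automorphisms. By (18),
$$n^c\mu(T)\le\sqrt{\mu(J_1)\mu(J_2)}\le\frac{e^{\Lambda(p)}}{\operatorname{aut}(T_0)}.\tag{20}$$

Assign to $\psi$ a *signature* consisting of $T_0$, $\psi(T_0)$, and a rooted spanning tree of each of the other $c$ components. At most $\operatorname{aut}(T_0)\,n^c\Delta^v$ maps share a signature. Indeed, there are $\operatorname{aut}(T_0)$ choices on $V(T_0)$, at most $n$ for each root, and at most $\Delta$ for each further tree vertex. By (20), each signature therefore contributes at most $\Delta^ve^{\Lambda(p)}$ to the sum in (19).

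We now count signatures. There are at most $(\Delta+2)^v\le(3\Delta)^v$ rooted forests in $H$, since each vertex is absent, is a root, or chooses a parent. Each of $T_0$ and $\psi(T_0)$ is determined by a spanning forest, together with the edges of $H$ missing inside its components. By fullness, there are at most $v$ such edges. Since $k\le v\Delta/2$, the number of choices for them is at most
$$\sum_{j\le v}\binom kj\le\Delta^v(1+1/\Delta)^k\le(2\Delta)^v .$$
So there are at most $(3\Delta)^{3v}(2\Delta)^{2v}$ signatures. Substituting in (19),
$$M(p)\le(108e\,\Delta^6)^ve^{\Lambda(p)}\le(3\Delta)^{6v}e^{\Lambda(p)}.\qquad∎$$

*Proof of Theorem 4.* We use a form of the planting argument of [MNSSZ, LPRZ]. The likelihood ratio is
$$\mathcal L(G)=\frac{P_p(G)}{Q_p(G)}=\frac{N(H,G)}{N(H)p^k},$$
and the posterior law of $H^*$ is uniform on the copies of $H$ in $G$. Let $H'$ be a posterior sample, conditionally independent of $H^*$ given $G$. Put $O=|H^*\cap H'|$. All expectations below are in the planted model. Expanding the square gives
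$$1-\operatorname{MMSE}(p)=\mathbb EO/k .$$

A graph containing a copy of $H$ contains a copy of $J_p$. Hence
$$\mathbb E[1/\mathcal L]=Q_p(\mathcal L>0)\le N(J_p)p^{|J_p|}=e^{-\Lambda(p)}.$$
Given $H^*$, a fixed copy $H''$ lies in $G$ with probability $p^{k-|H''\cap H^*|}$. So for every real $s$,
$$\mathbb E[\mathcal Le^{sO}]=\frac1{N(H)p^k}\,\mathbb E\sum_{H''}\mathbf 1\{H''\subseteq G\}\,e^{s|H''\cap H^*|}=M(pe^{-s}).$$
Jensen's inequality, applied to these two displays, gives
$$\mathbb E\log\mathcal L\ge\Lambda(p),\qquad\mathbb E\log\mathcal L+s\,\mathbb EO\le\log M(pe^{-s}).\tag{21}$$
Taking $s=0$ and using Lemma 9 proves (b).

Using $J_{pe^{-s}}$ as a candidate in the definition of $\Lambda(p)$ gives $\Lambda(pe^{-s})-\Lambda(p)\le s|J_{pe^{-s}}|$. So (21) and Lemma 9 yield
$$s\,\mathbb EO\le s\,|J_{pe^{-s}}|+\kappa\qquad\text{for every real }s.$$
Positive $s$ gives the upper bound in (a), and negative $s$ gives the lower bound.

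For (c), put $a=2Kp_E(H)$. By (2) and (17), $\mathbb P(T\subseteq A)\le a^{|T|}$ for every $T$. Therefore
$$M(p/e)\le\sum_{T\subseteq H}(ea/p)^{|T|}=(1+ea/p)^k .$$
Since $\Lambda\ge0$, (21) with $s=1$ gives $\mathbb EO\le kea/p$. This proves (c). ∎
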